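\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}

\newcommand{\hh}{\mathsf{HH}}
\newcommand{\coho}{\mathsf{H}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\bA}{\mathbf A}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\GL}{GL}

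\begin{document}

\title[Separable deformations of blocks with abelian defect groups]{The Gerstenhaber bracket and separable deformations of blocks with abelian defect groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Donald--Flanigan conjecture for all blocks with abelian defect groups, in every characteristic. Each such block deforms to a separable algebra whose matrix sizes are the degrees of its ordinary characters. The proof has two parts. Using complex $K$-theory, we show that every first order deformation of the integral group ring of an arbitrary finite group is unobstructed. We then show that a block has abelian defect groups if and only if the Gerstenhaber bracket with some integral class of degree two makes its Hochschild cohomology exact in positive degrees. Finally, we draw consequences for the Lie algebra in degree one. The classification of finite simple groups is not used.
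\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a finite group and let $k$ be a field of characteristic $p>0$. A deformation of $kG$ is a $k[[t]]$-algebra $\Gamma$, free of finite rank, with $\Gamma/t\Gamma=kG$. It is called separable if $\Gamma\otimes_{k[[t]]}k((t))$ is a separable algebra. In 1974, Donald and Flanigan \cite{DF} proposed that $kG$ always has such a deformation, as a modular replacement for Maschke's theorem. A separable deformation is a \emph{strong} solution if its matrix sizes agree with those of $\CC G$. The model is the Iwahori--Hecke algebra of the symmetric group.

Donald and Flanigan treated abelian groups. Schaps \cite{Sc} settled the case of cyclic Sylow $p$-subgroups, and Gerstenhaber and Schaps \cite{GS} that of a \emph{normal} abelian Sylow $p$-subgroup. Solutions are also known for most finite reflection groups \cite{GGS}, for generalized quaternion groups \cite{BG,Gi}, and for some metacyclic groups \cite{GA}. Since deformations can be transported along derived equivalences, Brou\'e's conjecture \cite{Br} predicts that normality can be dropped, and that every block with abelian defect groups has a separable deformation. This link goes back to Gerstenhaber and Schaps. A much weaker necessary condition is that the first Hochschild cohomology be nonzero when the algebra is not semisimple. For group algebras this was verified in \cite{FJL}, and for blocks with abelian defect groups only recently, by Antrobus \cite{An}.

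Deformations are governed by the Gerstenhaber structure on Hochschild cohomology \cite{G1,G2}. Meinel, Nguyen, Pauwels, Redondo and Solotar \cite{MNPRS} computed this structure for a family of special biserial algebras. Pointing to the work \cite{BKL1} on blocks, they asked how the Lie structure reflects representation theory. In this article we show that for blocks the bracket detects abelian defect groups, and we use it to construct the predicted deformations.

\begin{theorem*}
Let $G$ be a finite group. There is a deformation of $\ZZ G$ over $\ZZ[[t]]$ with the following property. For every algebraically closed field $k$ of prime characteristic and every block $B$ of $kG$ with abelian defect groups, the induced deformation $\Gamma$ of $B$ satisfies
\[
\Gamma\otimes_{k[[t]]}\overline{k((t))}\ \cong\ \prod_{\chi\in\Irr(B)}M_{\chi(1)}\big(\overline{k((t))}\big).
\]
In particular, if $G$ has abelian Sylow $p$-subgroups, then the Donald--Flanigan problem for $G$ has a strong solution over every field of characteristic $p$.
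\end{theorem*}

This is Theorem~\ref{th:main} together with Corollary~\ref{cor:DF}. The proof is uniform in $p$ and uses neither Brou\'e's conjecture nor the classification of finite simple groups. It rests on two results that apply to all finite groups. We call a Hochschild class of a block \emph{integral} if it lifts to the corresponding block in characteristic zero.

\begin{theorem*}
Let $G$ be a finite group.
\begin{enumerate}
\item Every class in $\hh^2(\ZZ G)$ is the infinitesimal of a deformation over $\ZZ[[t]]$.
\item Let $k$ be algebraically closed. A block $B$ of $kG$ has abelian defect groups if and only if there is an integral class $\mu\in\hh^2(B)$ for which the sequence
\[
\hh^0(B)\xrightarrow{[\mu,-]}\hh^1(B)\xrightarrow{[\mu,-]}\hh^2(B)\xrightarrow{[\mu,-]}\hh^3(B)\longrightarrow\cdots
\]
is exact in all positive degrees. Every deformation with such an infinitesimal is separable.
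\end{enumerate}
\end{theorem*}

See Theorems~\ref{th:unobstructed}, \ref{th:abelian} and~\ref{th:nonabelian} and Proposition~\ref{prop:separable}. Exactness is stronger than separability, so part (2) does not decide the Donald--Flanigan problem for blocks with nonabelian defect groups.

The article is organized in the following way. Section~\ref{sec:hh} collects background. Part (1) is proved in Section~\ref{sec:K}. In Section~\ref{sec:brauer} we show that the Brauer map preserves brackets up to torsion. Sections~\ref{sec:abelian} and~\ref{sec:nonabelian} treat abelian and nonabelian defect groups, respectively. The separable deformations are obtained in Section~\ref{sec:separable}, and Section~\ref{sec:lie} concerns the Lie algebra $\hh^1(B)$.

\section{Hochschild cohomology and deformations}\label{sec:hh}

Let $A$ be an algebra, free of finite rank over a commutative ring $R$. Its Hochschild cohomology $\hh^\bullet(A)$ is taken relative to $R$. A \textbf{deformation} of $A$ over $R[[t_1,\dots,t_h]]$ is an associative multiplication $m+\sum_i t_im_i+\cdots$ on $A[[t_1,\dots,t_h]]$, where $m$ is the multiplication of $A$. The classes $\mu_i\in\hh^2(A)$ of the $m_i$ are its \textbf{infinitesimals}. Associativity in order two gives $[\mu_i,\mu_j]=0$. Central idempotents of $A$ lift uniquely to central idempotents, so a deformation of $A$ induces a deformation of each block.

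\begin{lemma}\label{lem:bockstein}
Let $A$ be a finite dimensional algebra over a field $k$, and let $\Gamma$ be a deformation of $A$ over $k[[t]]$ with infinitesimal $\mu$. Then $d_\mu:=[\mu,-]$ is a differential and a graded derivation of $\hh^\bullet(A)$. Every element of its image lifts to a class in $\hh^\bullet(\Gamma)$ annihilated by $t$. Moreover, $d_\mu$ is exact in positive degrees if and only if $t\,\hh^n(\Gamma)=0$ for all $n>0$.
\end{lemma}

\begin{proof}
Up to sign, the Hochschild differential of $\Gamma$ is $[m+tm_1+\cdots,-]$. Hence $d_\mu$ is, up to sign, the Bockstein map $\hh^n(A)\to\hh^{n+1}(\Gamma)\to\hh^{n+1}(A)$. Together with the Poisson identity, this gives the first two assertions. The Hochschild complex of $\Gamma$ is a direct sum of shifts of $k[[t]]$ and of complexes $k[[t]]\xrightarrow{t^a}k[[t]]$. Both conditions in the last assertion say that summands of the first kind occur only in degree $0$, and that $a\le1$ for all the others.
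\end{proof}

\begin{notation}
From now on $k$ is algebraically closed of characteristic $p$, and $\OO$ is its ring of Witt vectors. A block of $kG$ is written $B=kGb$, and $b$ also denotes the lifted idempotent of $\OO G$. We put $\coho^\bullet(G)=\coho^\bullet(G,k)$. We use \cite{Be} for group cohomology and \cite{L2} for block theory.
\end{notation}

We identify the ring $\hh^\bullet(kG)$ with $\coho^\bullet(G,kG)$, where $G$ acts by conjugation \cite{SW}. It contains $\coho^\bullet(G)$ and is a finitely generated module over it. For $x\in\hh^\bullet(kG)$ and $g\in G$, the \textbf{component} $x_g\in\coho^\bullet(C_G(g))$ is obtained by restricting $x$ to $C_G(g)$ and taking the coefficient of $g$. The components give an additive isomorphism
\[
\hh^\bullet(kG)\cong\bigoplus_{[g]}\coho^\bullet(C_G(g)),
\]
where $[g]$ runs over the conjugacy classes. The same holds over $\ZZ$ and over $\OO$. For $h\in G$ and $H\le C_G(h)$, Frobenius reciprocity gives
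\begin{equation}\label{eq:product}
\res_H\big((xy)_h\big)=\sum_g\tr_{C_H(g)}^H\big(\res x_g\cdot\res y_{g^{-1}h}\big),
\end{equation}
where $g$ runs over representatives of the $H$-conjugacy classes in $G$.

The bracket is determined by the Batalin--Vilkovisky operator $\Delta$ of \cite{T}:
\begin{equation}\label{eq:BV}
[x,y]=\pm\big(\Delta(xy)-\Delta(x)y-(-1)^{|x|}x\Delta(y)\big).
\end{equation}
We use the description of $\Delta$ in \cite{BKL2}. For a central element $g$ of a group $H$, pullback along $\ZZ\times H\to H$, $(n,c)\mapsto g^nc$, has the form $x\mapsto1\otimes x+\iota\otimes\Delta_g(x)$, where $\iota$ generates $\coho^1(\ZZ)$. Then $(\Delta x)_g=\Delta_g(x_g)$, up to a sign convention. By its definition, $\Delta_g$ is a graded derivation of degree $-1$ which commutes with change of coefficients and with restriction to subgroups containing $g$.

\begin{definition}
A class in $\hh^2(B)$ is \textbf{integral} if it lies in the image of $\hh^2(\OO Gb)$. We write $\II(B)$ for the space of integral classes.
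\end{definition}

For a finite group $H$ we have $\coho^1(H,\ZZ)=0$, and $\coho^2(H,\ZZ)$ consists of the first Chern classes of the linear characters $H\to\CC^\times$. Thus $\hh^1(\OO Gb)=0$. Each component of an integral class $\mu$ is a $k$-linear combination of such Chern classes, and $\Delta\mu=0$.

\section{Deformations of $\ZZ G$: an approach by $K$-theory}\label{sec:K}

In this section $G$ is an arbitrary finite group. The group $\hh^3(\ZZ G)$, which contains the obstructions to deforming $\ZZ G$, is usually nonzero. Its analogue with complex $K$-theory in place of $\ZZ$ vanishes, so we work with the group ring over $K$-theory and take homotopy groups at the end. Arguments by evenness of this kind are familiar from the theory of ring spectra, see for example \cite{Ro}.

\begin{thm}\label{th:unobstructed}
Let $\mu_1,\dots,\mu_h\in\hh^2(\ZZ G)$. There is a deformation of $\ZZ G$ over $\ZZ[[t_1,\dots,t_h]]$ with infinitesimals $\mu_1,\dots,\mu_h$.
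\end{thm}

Let $K$ be the periodic complex $K$-theory spectrum, an $E_\infty$-ring. Let $\bA=K\wedge G_+$ be the group ring, an $E_1$-algebra over $K$. We identify $\pi_{2i}\bA$ with $\ZZ G$ by Bott periodicity; the odd homotopy groups vanish. Write $U=\GL_1(\bA)$ for the space of units. Write $\Aut(\bA)$ and $\Aut_{\rm mod}(\bA)$ for the spaces of automorphisms of $\bA$ as a $K$-algebra and as a $K$-module.

The space of $K$-algebra maps $\bA\to\bA$ is $\Map_*(BG,BU)$, and $BU$ is the space of free $\bA$-modules of rank one, see \cite{ABGHR}. Consider the fibre sequence
\begin{equation}\label{eq:fibre}
\Map_*(BG,BU)\longrightarrow\Map(BG,BU)\longrightarrow BU,
\end{equation}
based at the identity of $\bA$. The space $\Aut(\bA)$ is a union of components of the fibre, and the connecting map $U\to\Aut(\bA)$ is conjugation. The base point of $\Map(BG,BU)$ is the right module $\bA$ with its left $G$-action. The loop space at this point is therefore $U^{hG}=\GL_1(\bA^{hG})$, where homotopy fixed points are taken for the conjugation action. Decomposing $G$ into conjugacy classes gives
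\begin{equation}\label{eq:hfp}
\pi_j(\bA^{hG})=\prod_{[g]}K^{-j}(BC_G(g)).
\end{equation}
By the Atiyah--Segal theorem \cite{AS}, this group vanishes for odd $j$. For even $j$, its image in $\pi_j\bA=\ZZ G$ is the center of $\ZZ G$.

\begin{lemma}\label{lem:injective}
For $i\ge1$, the map $\pi_{2i}\Aut(\bA)\to\pi_{2i}\Aut_{\rm mod}(\bA)$ is injective.
\end{lemma}

\begin{proof}
The homotopy sequence of \eqref{eq:fibre} contains
\[
\pi_{2i}(\bA^{hG})\longrightarrow\pi_{2i}\bA\longrightarrow\pi_{2i}\Aut(\bA)\longrightarrow\pi_{2i-1}(\bA^{hG})=0.
\]
So conjugation identifies $\pi_{2i}\Aut(\bA)$ with $\ZZ G/Z(\ZZ G)$. The class of $a\in\ZZ G$ maps to $x\mapsto ax-xa$ in $\pi_{2i}\Aut_{\rm mod}(\bA)=\operatorname{End}_\ZZ(\ZZ G)$, and this is zero only for central $a$.
\end{proof}

A pointed map $Y\to B\Aut(\bA)$ defines a bundle of $K$-algebras on $Y$ with fibre $\bA$. Let $\Lambda(Y)$ be $\pi_0$ of its spectrum of sections. This is an associative $K^0(Y)$-algebra.

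\begin{lemma}\label{lem:free}
Suppose that $Y$ is a finite connected complex with only even dimensional cells. Then the underlying bundle of $K$-modules is trivial. Moreover, the elements of $G$ lift to $\Lambda(Y)$, and any choice of lifts is a $K^0(Y)$-basis.
\end{lemma}

\begin{proof}
The Atiyah--Hirzebruch spectral sequence for the sections starts from $\coho^s(Y,\pi_j\bA)$, which vanishes unless $s$ and $j$ are even. It collapses, so the elements of $G$ lift to sections. Such lifts define a map from the trivial bundle with fibre $K^{\oplus|G|}$. This map is an equivalence at the base point, and hence everywhere.
\end{proof}

In particular, a based loop $\gamma=(\gamma_s)_{s\in S^1}$ in $\Aut(\bA)$ is the clutching function of a bundle on $S^2$. It defines a deformation of $\ZZ G$ over $K^0(S^2)=\ZZ[t]/(t^2)$, whose class we denote by $\kappa(\gamma)\in\hh^2(\ZZ G)$.

\begin{lemma}\label{lem:firstorder}
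The map $\kappa:\pi_1\Aut(\bA)\to\hh^2(\ZZ G)$ is surjective.
\end{lemma}

\begin{proof}
In $\coho^2(G,\ZZ G)$, the class $\kappa(\gamma)$ is represented by the factor set
\[
(g,g')\longmapsto\tilde g\,\tilde g'\,(\widetilde{gg'})^{-1}-1\ \in\ t\,\ZZ G
\]
of any lifts $\tilde g\in\Lambda(S^2)$. Since $\pi_1U=0$, the loop $s\mapsto\gamma_s(g)$ bounds a disc $N_g$ in $U$. Let $\tilde g$ be the section equal to $g$ on one hemisphere and to $N_g$ on the other. The value of the factor set is then the class in $\pi_2U=\ZZ G$ of the sphere obtained by gluing $N_gN_{g'}$ to $N_{gg'}$ along the homotopy $\gamma_s(g)\gamma_s(g')\simeq\gamma_s(gg')$, translated by $(gg')^{-1}$.

Now let $\gamma^\sharp\in U^{hG}$ be the image of $\gamma$ under \eqref{eq:fibre}. It is a section of a bundle on $BG$ with fibre $U$. Give $BG$ the cell structure of the bar construction. Then $\gamma^\sharp$ equals $1$ at the vertex, it is the loop $\gamma_s(g)g^{-1}$ on the edge $g$, and it is given by the above homotopy on the triangle $(g,g')$. The discs $N_g$ thus deform $\gamma^\sharp$ to the constant section over the $1$-skeleton, and the same spheres as before form the difference cocycle over the $2$-skeleton. Hence $\kappa(\gamma)$ is, up to sign, the class in $\coho^2(G,\pi_2\bA)$ which represents $\gamma^\sharp-1\in\pi_0(\bA^{hG})$ in the homotopy fixed point spectral sequence.

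Under \eqref{eq:hfp}, this spectral sequence is the product of the Atiyah--Hirzebruch spectral sequences of the spaces $BC_G(g)$. Given $\mu\in\hh^2(\ZZ G)$, choose line bundles $L_g$ on $BC_G(g)$ with $c_1(L_g)=\mu_g$. The element $x=([L_g]-1)_{[g]}$ of $\pi_0(\bA^{hG})$ maps to zero in $\pi_0\bA$ and is represented by $\mu$. The element $1+x$ is a unit, since an endomorphism of a local system is invertible when it is so on the fibre. By \eqref{eq:fibre}, we have $1+x=\gamma^\sharp$ for some $\gamma$, and $\kappa(\gamma)=\pm\mu$ with a sign independent of $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:unobstructed}]
Let $Y_i$ be the $2i$-skeleton of $(\CC P^\infty)^h$, so that
\[
K^0(Y_i)=\ZZ[t_1,\dots,t_h]/(t_1,\dots,t_h)^{i+1}.
\]
The space $Y_1$ is a wedge of $h$ two-spheres. By Lemma~\ref{lem:firstorder}, there is a map $Y_1\to B\Aut(\bA)$ which realizes $\mu_j$ on the $j$-th sphere.

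Suppose that this map has been extended to $Y_i$. Its composite to $B\Aut_{\rm mod}(\bA)$ is null-homotopic by Lemma~\ref{lem:free}. The attaching map of a $(2i+2)$-cell therefore gives an element of $\pi_{2i+1}B\Aut(\bA)$ which vanishes in $\pi_{2i+1}B\Aut_{\rm mod}(\bA)$. This element is zero by Lemma~\ref{lem:injective}, so the map extends to $Y_{i+1}$. By Lemma~\ref{lem:free}, the algebra $\varprojlim_i\Lambda(Y_i)$ is the required deformation.
\end{proof}

\begin{cor}\label{cor:integral}
Let $B$ be any block of $kG$. Every $\mu\in\II(B)$ is the infinitesimal of a deformation of $B$ over $k[[t]]$. In particular $d_\mu^2=0$. Moreover, $[\II(B),\II(B)]=0$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{th:unobstructed} to generators $\mu_i$ of $\hh^2(\ZZ G)$. The images of the $\mu_i$ span $\II(B)$, and their brackets vanish. If $\mu=b\sum c_i\mu_i$ with $c_i\in k$, substitute $t_i=c_it$ and pass to the block.
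\end{proof}

\section{Gerstenhaber brackets and the Brauer map}\label{sec:brauer}

Let $Q\le G$ be an elementary abelian $p$-subgroup and put $C=C_G(Q)$. Restriction to $C$, followed by the projection $kG\to kC$, defines a map
\[
\rho:\hh^\bullet(kG)\longrightarrow\coho^\bullet(C,kG)\longrightarrow\hh^\bullet(kC).
\]
In degree $0$ it is the Brauer map $\Br_Q$. It sends integral classes to integral classes.

Let $\Sigma$ be the set of homogeneous elements of even degree in $\coho^\bullet(C)$ whose restriction to $Q$ is not nilpotent. This set is closed under products, because $\coho^\bullet(Q)$ is a domain modulo nilpotents. We call an element of an $\coho^\bullet(C)$-module \textbf{negligible} if it is annihilated by some element of $\Sigma$.

\begin{prop}\label{prop:brauer}
\leavevmode
\begin{enumerate}
\item If $L\le C$ does not contain $Q$, then every transfer from $L$ to $C$, with any coefficients, is negligible.
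\item The negligible elements form an ideal $\mathcal N$ of $\hh^\bullet(kC)$ which is stable under $\Delta$. The induced map $\hh^\bullet(kG)\to\hh^\bullet(kC)/\mathcal N$ preserves products and brackets.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Since $Q$ is central in $C$, it is not conjugate in $C$ to a subgroup of $L$. By Quillen stratification \cite[\S5.6]{Be}, the image of the variety of $Q$ in that of $C$ is not contained in the image of the variety of $L$. Hence some $f\in\Sigma$ restricts to zero on $L$, and $f\tr_L^C(x)=\tr_L^C(\res_L(f)x)=0$.

(2) It is clear that $\mathcal N$ is an ideal. Each $\Delta_g$ is a derivation, so $\Delta(f^px)=f^p\Delta(x)$ for $f\in\Sigma$. Thus $\mathcal N$ is stable under $\Delta$.

Write $kG=kC\oplus M$, where $M$ is the permutation module on $G\setminus C$. No stabilizer of a point of $G\setminus C$ contains $Q$, so $\coho^\bullet(C,M)$ consists of negligible elements by (1). Therefore $\res_C(x)-\rho(x)$ is negligible for every $x$. As restriction is multiplicative, $\rho$ is multiplicative modulo $\mathcal N$. Finally, $\rho(x)_g$ is the restriction of $x_g$ to $C_C(g)$ for $g\in C$, so $\rho$ commutes with $\Delta$. Now apply \eqref{eq:BV}.
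\end{proof}

\section{Gerstenhaber brackets for abelian defect groups}\label{sec:abelian}

In this section we construct an exact differential $d_\mu$. We first find it on a quotient of $\hh^\bullet(B)$ which depends only on local data, and then show that exactness passes to $\hh^\bullet(B)$.

\begin{notation}
Let $(D,e_D)$ be a maximal $B$-Brauer pair, with $D$ abelian of rank $n$. Put $Q=\{x\in D\mid x^p=1\}$ and $C=C_G(Q)$. Let $e$ be the block of $kC$ with $(Q,e)\le(D,e_D)$, and put $N=N_G(Q,e)$. The inertial quotient $E=N_G(D,e_D)/C_G(D)$ is a $p'$-group acting faithfully on $D$.
\end{notation}

\begin{lemma}\label{lem:local}
We have $N/C\cong E$, and $\OO Ce$ is a matrix algebra over $\OO D$. There is an $E$-equivariant isomorphism $Z(kCe)\cong kD$. It induces an $E$-equivariant isomorphism of Gerstenhaber algebras $\hh^\bullet(kCe)\cong\hh^\bullet(kD)$.
\end{lemma}

\begin{proof}
The pair $(D,e_D)$ is also a maximal Brauer pair of $kCe$, so $N=C\,N_G(D,e_D)$ by the Frattini argument. A $p'$-automorphism of $D$ which is trivial on $Q$ is trivial \cite[Theorem 5.2.4]{Go}. Hence $N_C(D,e_D)=C_G(D)$ and $N/C\cong E$. So $e$ has abelian defect group and trivial inertial quotient. Such a block is nilpotent, and $\OO Ce$ is a matrix algebra over $\OO D$, by \cite{BP,Pu}.

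The map $z\mapsto\Br_D(z)e_D$ sends $Z(kCe)$ onto the $N_C(D,e_D)$-invariants of $kC_G(D)e_D$, that is, onto its center. This center is $kDe_D\cong kD$, because $D$ is a central defect group of $e_D$. The map commutes with $N_G(D,e_D)$, and it is bijective because both sides have dimension $|D|$.

Finally, $kCe$ is a matrix algebra over its center, which is local. Automorphisms fixing the center are therefore inner, and the Morita isomorphism $\hh^\bullet(kCe)\cong\hh^\bullet(Z(kCe))$ is compatible with all automorphisms of $kCe$.
\end{proof}

The next lemma uses an equivariant deformation of $kD$, an idea taken from \cite{GS}.

\begin{lemma}\label{lem:mu0}
There is an $E$-invariant integral class $\mu_0\in\hh^2(kCe)$ such that $d_{\mu_0}$ is exact in positive degrees.
\end{lemma}

\begin{proof}
The group $D$ is a direct product of $E$-stable homocyclic groups $D_a$ \cite[Theorem 5.2.2]{Go}. Let $J_a$ be the augmentation ideal of $\FF_pD_a$, and choose an $E$-stable complement $V_a$ of $J_a^2$ in $J_a$. Let $x_1,\dots,x_n$ be the union of $\FF_p$-bases of the $V_a$. For $x_i\in V_a$, let $q_i$ be the exponent of $D_a$. Then $kD=k[x_1,\dots,x_n]/(x_i^{q_i})$, and
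\[
T=k[[t]][x_1,\dots,x_n]/(x_i^{q_i}-tx_i\mid1\le i\le n)
\]
is a deformation of $kD$. The expression $v^{q}-tv$ is $\FF_p$-linear in $v$ when $q$ is a power of $p$. So the action of $E$ extends to $T$, and the infinitesimal $\mu_0$ of $T$ is $E$-invariant.

For $n=1$ the derivative of the relation is $-t$, so the periodic resolution shows that the Hochschild complex of $T$ is homotopy equivalent to
\[
T\xrightarrow{\ 0\ }T\xrightarrow{\ -t\ }T\xrightarrow{\ 0\ }T\xrightarrow{\ -t\ }\cdots.
\]
For general $n$ we get a tensor product of such complexes over $k[[t]]$. This is the direct sum of a module in degree $0$ and a complex on which $t$ is null-homotopic. By Lemma~\ref{lem:bockstein}, $d_{\mu_0}$ is exact in positive degrees.

Transport $\mu_0$ to $kCe$ by Lemma~\ref{lem:local}. Under any isomorphism $\OO Ce\cong M_r(\OO D)$, it corresponds to a commutative first order deformation of $kD$. If $g_1,\dots,g_n$ is a basis of $D$, with $g_i$ of order $q_i$, then such a deformation is given by equations $g_i^{q_i}=1+th_i$ with $h_i\in kD$. Lifting the $h_i$ to $\OO D$ shows that $\mu_0$ is integral.
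\end{proof}

We will need the following theorem of Linckelmann \cite{L1}. For any block, the Hochschild cohomology ring and the block cohomology ring are isomorphic modulo nilpotent ideals. The block cohomology ring is a subring of $\coho^\bullet(D)$ over which $\coho^\bullet(D)$ is finite. In our situation, $\hh^\bullet(B)$ modulo its nilradical is therefore a domain of Krull dimension $n$.

\begin{prop}\label{prop:top}
The map $\theta(x)=e\rho(x)$ is a surjective homomorphism of Gerstenhaber algebras
\[
\theta:\hh^\bullet(B)\longrightarrow\hh^\bullet(kCe)^E
\]
with nilpotent kernel. Every $E$-invariant integral class has an integral preimage.
\end{prop}

\begin{proof}
We first check that $\hh^\bullet(kCe)$ has no nonzero negligible elements. This ring is isomorphic to $kD\otimes\coho^\bullet(D)$. It is free over a polynomial subring $P$ on $n$ generators of degree two, and every homogeneous element of even degree has a $p$-power in $P$. For $f\in\Sigma$, the class $fe$ restricts to $\res_Q(f)\otimes e$ on $Q$, so it is not nilpotent. A power of $fe$ is thus a nonzero element of $P$, and $fe$ is not a zero divisor.

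By Proposition~\ref{prop:brauer}, the map $\theta$, defined on all of $\hh^\bullet(kG)$, preserves products and brackets. We have $\theta(b)=e$. The image is $N$-invariant, because the projection $kG\to kCe$ is $N$-equivariant.

Let $y\in\hh^\bullet(kCe)^E$. As $D$ is a defect group of $e$, we can write $e=\tr_D^C(w)$ with $w\in(\OO Ce)^D$. Put $y'=w\res_D(y)$, so that $y=\tr_D^C(y')$. Put $x=b\tr_D^G(y')$. This class is integral if $y$ is. The Mackey formula gives
\[
\res_C\tr_D^G(y')=\sum_{g\in C\backslash G/D}\tr_{C\cap{}^gD}^C\res({}^gy').
\]
The terms with $Q\not\le{}^gD$ are negligible. We have $Q\le{}^gD$ if and only if $g\in N_G(Q)$, and then the double coset is $gC$ and the term is ${}^gy\in\hh^\bullet(kC\,{}^ge)$. Multiplication by $e$ leaves only the terms with $g\in N$. Hence $\theta(x)=|E|\,y$, and $|E|$ is invertible in $k$.

The target of $\theta$ has Krull dimension $n$. A proper quotient of an affine domain has smaller dimension, so Linckelmann's theorem shows that $\ker\theta$ is nilpotent.
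\end{proof}

\begin{thm}\label{th:abelian}
If $B$ has abelian defect groups, there is an integral class $\mu\in\hh^2(B)$ such that $d_\mu$ is exact in positive degrees.
\end{thm}

\begin{proof}
Put $\mathcal H=\hh^\bullet(B)$, and choose $\mu\in\II(B)$ with $\theta(\mu)=\mu_0$. Then $d=d_\mu$ is a differential by Corollary~\ref{cor:integral}. Choose homogeneous $f_1,\dots,f_s\in\coho^\bullet(G)$ of positive even degrees such that $\coho^\bullet(G)$ is finite over $k[f_1,\dots,f_s]$. After replacing them by their $p$-th powers, we have $d(f_ib)=0$.

We claim that each $f_ib$ is nilpotent in the cohomology ring of $(\mathcal H,d)$. By Lemma~\ref{lem:mu0}, the cycle $\theta(f_ib)$ is a boundary. Averaging over $E$ shows that it is the boundary of an invariant element, which has the form $\theta(a_i)$. Then $f_ib-d(a_i)$ is a cycle in $\ker\theta$. It is nilpotent by Proposition~\ref{prop:top}, and the claim follows.

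Next we bound the local cohomology of $\mathcal H$ at $\mathfrak m=(f_1,\dots,f_s)$. Write $b=\tr_D^G(v)$ with $v\in B^D$. Restriction to $D$ is split by $x\mapsto\tr_D^G(vx)$. So $\mathcal H$ is a direct summand of the $\coho^\bullet(G)$-module $\coho^\bullet(D,kG)$, which is a sum of modules $\coho^\bullet(R)$ with $R\le D$. If $R$ has rank $r$, then $\coho^\bullet(R)$ is free over a polynomial ring on $r$ generators of degree two, with a basis in degrees at most $r$. Its local cohomology therefore lies in cohomological degree $r$ and internal degrees at most $-r$. Consequently
\begin{equation}\label{eq:regularity}
\coho^i_{\mathfrak m}(\mathcal H)_j=0\qquad\text{for }i+j>0.
\end{equation}

Consider the \v Cech complex
\[
\mathcal H\longrightarrow\bigoplus_i\mathcal H[f_i^{-1}]\longrightarrow\bigoplus_{i<j}\mathcal H[(f_if_j)^{-1}]\longrightarrow\cdots.
\]
With $d$ as vertical differential, it is a double complex with finitely many columns. By the claim, every column except the first is exact. Its total cohomology is thus the cohomology of $(\mathcal H,d)$. The cohomology of the rows is the local cohomology of $\mathcal H$, so by \eqref{eq:regularity} the total cohomology vanishes in positive degrees.
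\end{proof}

\section{Gerstenhaber brackets for nonabelian defect groups}\label{sec:nonabelian}

We now prove the converse of Theorem~\ref{th:abelian}.

\begin{thm}\label{th:nonabelian}
Let $B$ be a block with a nonabelian defect group $D$, and let $\mu\in\II(B)$. Then $d_\mu$ has nonzero cohomology in infinitely many degrees.
\end{thm}

\begin{proof}
Choose $Q\le Z(D)\cap[D,D]$ of order $p$ and put $C=C_G(Q)$. Let $(Q,e)$ be contained in a maximal $B$-Brauer pair $(D,e_D)$, and let $\lambda:Z(kC)\to k$ be the central character of $e$. Write $K_h$ for the class sum of $h\in C$. Since $Q$ is central in $C$, restriction maps $\hh^\bullet(kC)$ to $\coho^\bullet(Q)\otimes Z(kC)$. We obtain a ring homomorphism
\[
\phi:\hh^\bullet(kC)\longrightarrow\coho^\bullet(Q)/\text{nilpotents},\qquad\phi(x)=\sum_{[h]}\lambda(K_h)\res_Q(x_h).
\]
The target is a domain, so $\phi$ annihilates negligible elements. If $\lambda(K_h)\ne0$, then $C_C(h)$ contains a defect group of $e$. We may therefore assume that every $h$ in the sum centralizes $D$.

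Put $\nu=\rho(\mu)$. We claim that $\phi([\nu,a])=0$ for all $a\in\hh^\bullet(kC)$. If $h$ centralizes $D$, then every linear character of $C_C(h)$ is trivial on $Q$. Hence $\phi(\nu)=0$. Also $\Delta\nu=0$. By \eqref{eq:BV}, it remains to show that $\res_Q\Delta_h\big((\nu a)_h\big)=0$ for such $h$.

Put $H=D\langle h\rangle$. By \eqref{eq:product}, the restriction of $(\nu a)_h$ to $H$ is a sum of terms
\[
u=\tr_L^H(\res\nu_g\cdot\res a_{g^{-1}h}),\qquad L=C_H(g)\ge Q.
\]
We distinguish two cases.
\begin{itemize}
\item $L\langle h\rangle\ne H$. The index of $L\langle h\rangle$ is divisible by $p$, and $L\langle h\rangle$ contains the central subgroup $Q\langle h\rangle$ of $H$. By the Mackey formula, $u$ restricts to zero on $Q\langle h\rangle$. Hence $\res_Q\Delta_h(u)=0$.
\item $L\langle h\rangle=H$. Then $[L,L]=[H,H]$, so the linear characters of $L$ extend to $H$. Thus $\res_L\nu_g=\res_L\alpha$, where $\alpha$ is a combination of Chern classes of linear characters of $H$. By Frobenius reciprocity, $u=\alpha u'$ for some $u'$. We have $\Delta_h\alpha=0$, and $\res_Q\alpha=0$ because $Q\le[H,H]$. So $\res_Q\Delta_h(u)=0$ again.
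\end{itemize}
This proves the claim. By Proposition~\ref{prop:brauer}, the map $\phi\rho$ annihilates the image of $d_\mu$.

Choose $f\in\coho^\bullet(G)$ of positive even degree whose restriction to $Q$ is not nilpotent. For every $j\ge1$, the class $f^{pj}b$ is a cycle. Since $\lambda(\Br_Q(b))=1$, we have $\phi\rho(f^{pj}b)=\res_Q(f)^{pj}\ne0$. So none of these cycles is a boundary.
\end{proof}

\section{Separable deformations}\label{sec:separable}

\begin{prop}\label{prop:separable}
Let $B$ be a block of $kG$, and let $\Gamma$ be a deformation of $B$ over $k[[t]]$ with infinitesimal $\mu$. If $d_\mu$ is exact in positive degrees, then $\Gamma$ is a separable deformation.
\end{prop}

\begin{proof}
Choose $f_1,\dots,f_s\in\coho^\bullet(G)$ as in the proof of Theorem~\ref{th:abelian}. The cycles $f_ib$ are boundaries. By Lemma~\ref{lem:bockstein}, they lift to classes $\tilde f_i\in\hh^\bullet(\Gamma)$ with $t\tilde f_i=0$.

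Let $L$ be a module over the enveloping algebra $\Gamma^e$ which is free of finite rank over $k[[t]]$, and put $M^j=\hh^j(\Gamma,L)$. Then $M^\bullet/tM^\bullet$ embeds in $\hh^\bullet(B,L/tL)=\coho^\bullet(G,L/tL)$. The latter is a Noetherian module over $k[f_1,\dots,f_s]$ by the Evens--Venkov theorem. For large $j$ we therefore have
\[
M^j=\sum_i\tilde f_iM^{j-|f_i|}+tM^j.
\]
By Nakayama's lemma the last summand can be omitted. Hence $tM^j=0$ for large $j$.

Put $S=\Gamma\otimes_{k[[t]]}k((t))$ and take for $L$ a lattice in $S^e/\operatorname{rad}S^e$. We find that $S$ has finite projective dimension over $S^e$. Any linear lift of a symmetrizing form of $B$ is a Frobenius form on $\Gamma$. So $S$ and $S^e$ are self-injective, and $S$ is a projective $S^e$-module. This means that $S$ is separable.
\end{proof}

We will use a standard fact about an algebra which is free of finite rank over a Noetherian domain. The primes at which its fibre is separable form an open set. Over this set the algebra is Azumaya over an \'etale center, so all its geometric fibres there have the same matrix sizes.

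\begin{thm}\label{th:main}
Let $G$ be a finite group. There is a deformation $\Lambda$ of $\ZZ G$ over $\ZZ[[t]]$ with the following property. Let $k$ be algebraically closed of any prime characteristic, and let $B$ be a block of $kG$ with abelian defect groups. Then the corresponding block $\Gamma$ of $\Lambda\otimes_{\ZZ[[t]]}k[[t]]$ satisfies
\[
\Gamma\otimes_{k[[t]]}\overline{k((t))}\ \cong\ \prod_{\chi\in\Irr(B)}M_{\chi(1)}\big(\overline{k((t))}\big).
\]
\end{thm}

\begin{proof}
Blocks are defined over $\overline{\FF}_p$, and every deformation of a block of defect zero is separable. So only finitely many blocks impose a condition. By Theorem~\ref{th:unobstructed}, there is a deformation $\Lambda'$ of $\ZZ G$ over $\ZZ[[t_1,\dots,t_h]]$ whose infinitesimals generate $\hh^2(\ZZ G)$.

Let $B$ have abelian defect groups, and let $\Gamma'_B$ be the induced deformation of $B$ over $k[[t_1,\dots,t_h]]$. A suitable substitution $t_i=c_it$, with $c_i\in k$, gives a deformation whose infinitesimal is the class $\mu$ of Theorem~\ref{th:abelian}. It is separable by Proposition~\ref{prop:separable}. The separable locus of $\Gamma'_B$ is therefore nonempty. It contains the set where $F_B\ne0$, for some nonzero $F_B\in k[[t_1,\dots,t_h]]$.

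By Dickson's lemma, only finitely many monomials of $F_B$ are minimal for divisibility. Choose positive integers $n_1,\dots,n_h$ such that, for each of the finitely many $B$, these monomials become distinct powers of $t$ under $t_i=t^{n_i}$. Then $F_B(t^{n_1},\dots,t^{n_h})\ne0$, since its lowest term comes from a single monomial. Let $\Lambda$ be obtained from $\Lambda'$ by this substitution. Then $\Gamma$ is a separable deformation for every $B$ with abelian defect groups.

Finally, consider the block of $\Lambda\otimes_{\ZZ[[t]]}\OO[[t]]$ which deforms $\OO Gb$. Its fibre at the prime $(p)$ is $\Gamma\otimes_{k[[t]]}k((t))$, and its fibre at the prime $(t)$ is $\OO Gb[1/p]$. Both are separable, so they have the same matrix sizes.
\end{proof}

\begin{cor}\label{cor:DF}
Let $G$ have abelian Sylow $p$-subgroups, and let $F$ be any field of characteristic $p$. Then $FG$ has a separable deformation with the same matrix sizes as $\CC G$.
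\end{cor}

\begin{proof}
All $p$-blocks of $G$ have abelian defect groups. By Theorem~\ref{th:main}, the algebra $\Lambda\otimes_{\ZZ[[t]]}\FF_p((t))$ becomes $\prod_{\chi\in\Irr(G)}M_{\chi(1)}$ over an extension field. Now take $\Lambda\otimes_{\ZZ[[t]]}F[[t]]$.
\end{proof}

\section{The Lie algebra $\hh^1(B)$ and the Lie module $\II(B)$}\label{sec:lie}

We close with consequences in degree one. A \textbf{left-symmetric product} on a Lie algebra is a bilinear product $*$ such that $\xi*\eta-\eta*\xi=[\xi,\eta]$ and left multiplication is a representation.

\begin{thm}\label{th:lie}
Let $B$ be a block with an abelian defect group $D$, and let $\mu$ be as in Theorem~\ref{th:abelian}.
\begin{enumerate}
\item The space $\II(B)$ is an $\hh^1(B)$-submodule of $\hh^2(B)$, and $\xi\mapsto[\xi,\mu]$ is a bijection $\hh^1(B)\to\II(B)$.
\item The Lie algebra $\hh^1(B)$ has a left-symmetric product with a right identity.
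\item If $D\ne1$, the algebraic group $\Out(B)$ has positive dimension.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The class $\mu$ and all elements of $Z(B)$ lift to $\OO Gb$, and $\hh^1(\OO Gb)=0$. Hence $d_\mu$ vanishes in degree $0$, and by exactness it is injective in degree $1$. Its image in degree $2$ equals its kernel there, which contains $\II(B)$ by Corollary~\ref{cor:integral}. Now $\hh^1(B)$ and $\II(B)$ are the kernel and the cokernel of $p$ on the finite length module $\hh^2(\OO Gb)$, so they have the same dimension. Thus
\[
[\hh^1(B),\mu]=\II(B)=\hh^2(B)\cap\ker d_\mu.
\]
For $\xi\in\hh^1(B)$ and $\nu\in\II(B)$, the Jacobi identity gives $[[\xi,\nu],\mu]=[\xi,[\nu,\mu]]-[\nu,[\xi,\mu]]=0$. So $[\xi,\nu]\in\II(B)$.

(2) Define $\xi*\eta$ by $[\xi*\eta,\mu]=[\xi,[\eta,\mu]]$. Left multiplication is the representation of (1), and the Jacobi identity gives $\xi*\eta-\eta*\xi=[\xi,\eta]$. The element $\varepsilon$ with $[\varepsilon,\mu]=\mu$ is a right identity.

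(3) Put $S=\prod_{\chi\in\Irr(B)}M_{\chi(1)}(k)$. By Theorem~\ref{th:main}, $B$ lies in the closure of the orbit of $S$ in the variety of algebra structures on $k^{\dim B}$. Since $B$ is not semisimple, its own orbit has smaller dimension. Therefore
\[
\dim\Aut(B)>\dim\Aut(S)=\dim B-|\Irr(B)|=\dim B-\dim Z(B),
\]
and the right hand side is the dimension of the group of inner automorphisms of $B$.
\end{proof}

The Lie algebra of $\Out(B)$ embeds in $\hh^1(B)$. Part (3) therefore strengthens the nonvanishing theorem of \cite{An} for abelian defect groups.

\end{document}
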